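\documentclass[]{article}
\usepackage[T1]{fontenc}
\usepackage{amsthm,amsmath,amssymb,natbib}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\PSH}{\mathcal{P}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\Lp}{\mathcal{L}^+}
\newcommand{\one}{\mathbf{1}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Monge--Amp\`ere limit of the empirical Christoffel function and the exact sample size for support estimation}
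\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the limit of the empirical Christoffel function $\Lambda_{\mu_n,d}$ when the sample size $n$ is proportional to the dimension $s(d)$ of the space of polynomials. Let $\mu$ be any compactly supported law with a density on $\R^p$, and let $n/s(d)\to c>1$. Then $-\frac1{2d}\log\Lambda_{\mu_n,d}$ converges to the smallest nonnegative plurisubharmonic function of logarithmic growth whose Monge--Amp\`ere measure is at most $c\mu$. This extends the constrained equilibrium theory of univariate discrete orthogonal polynomials to random points in every dimension. For bounded densities which are positive almost everywhere on their support, with no condition on the boundary, we deduce that the Christoffel support estimator is consistent if and only if $n/s(d)\to\infty$. The proof also works on projective manifolds. It shows that the hypersurface through $s(d)-1$ random points converges to the solution of the Calabi--Yau equation, which yields a formula conjectured by Berman.
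\end{abstract}

\section{Introduction}

The empirical Christoffel function $\Lambda_{\mu_n,d}$ is obtained from $n$ points of $\R^p$ by inverting their moment matrix, whose size is $s(d)=\binom{d+p}{p}$. It stands in for the Christoffel function $\Lambda_{\mu,d}$ of the unknown law $\mu$ of the points. The latter decays exponentially with the degree $d$ outside the support $S$ of $\mu$, and typically only polynomially inside. This led \citet{LP} to estimate $S$ by a set of the form $\{\Lambda_{\mu_n,d}\ge\gamma\}$.

The basic question about this method is how large $d$ may be for a given $n$. \citet{VBP} gave a sufficient condition. They assume that $\partial S$ is smooth and that the density is at least a multiple of $\dist(\cdot,\partial S)^r$. They show that $\Lambda_{\mu_n,d}$ is uniformly close to $\Lambda_{\mu,d}$ when $n\gg d^{p+2r+1}\log d$, and they obtain rates for support estimation with $n$ of order $d^{p+2r+2}$. However, the moment matrix is invertible as soon as $n\ge s(d)\sim d^p/p!$. Matrix concentration says nothing near this size. In particular, it does not tell where the method stops working, or what it computes then. We answer both questions.

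\subsection*{Contribution}
We obtain three groups of results.
\begin{enumerate}
\item When $n/s(d)\to c\in(1,\infty)$, we show that $\Lambda_{\mu_n,d}$ behaves like $e^{-2du_c}$, where $u_c$ solves the free boundary problem
\[
u_c\ge0,\qquad \MA(u_c)\le c\mu,\qquad \MA(u_c)=c\mu\ \text{ on }\{u_c>0\}.
\]
Here $\MA$ is the complex Monge--Amp\`ere operator. The leverage scores of the sample are asymptotically distributed as $\MA(u_c)$. No regularity of the support or of the density is needed.
\item We prove that $n/s(d)\to\infty$ is necessary and sufficient for consistent support estimation, for all bounded densities which are positive almost everywhere on $S$. Under further geometric conditions, the same threshold governs the Bernstein--Markov property of $\mu_n$ and the convergence of $\Lambda_{\mu_n,d}/\Lambda_{\mu,d}$ to $1$. For smooth supports and densities comparable to $\dist(\cdot,\partial S)^r$, the part of $S$ on which $\Lambda_{\mu_n,d}$ is exponentially small has volume of exact order $c^{-2/(2r+1)}$.
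\item At the critical ratio $c=1$, we prove a law of large numbers for the multivariate Vandermonde determinant of independent points. We also identify the limit of the algebraic hypersurface through $s(d)-1$ such points.
\end{enumerate}

\subsection*{Comparison with the existing literature}
For a fixed Bernstein--Markov measure, the Christoffel function is governed by the equilibrium measure of the support. In several variables this is due to \citet{BB} and \citet{BBW}. See \citet{BBCL} for a survey, and \citet{MV} and \citet{BHV} for later work on population kernels. The volume asymptotics of \citet{BB} are the main outside input of our proof.

For $p=1$, polynomials orthogonal on a number of nodes proportional to the degree are described by an equilibrium problem with an upper constraint. This was discovered by \citet{Rak} and developed by \citet{DS} and \citet{BKMM}. Our equation reduces to theirs in that case. The univariate theory rests on the product formula for the Vandermonde determinant, which has no analogue for $p\ge2$. Its direct extension is even false for regular grids, see Section \ref{sec:illustration}. We are not aware of an earlier result of this type for general densities in several variables.

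Multivariate results for random points, such as \citet{CDL}, \citet{VBP} and \citet{XN}, use matrix concentration. For unweighted samples from $\mu$, this requires $n$ to exceed $\sup_S\Lambda_{\mu,d}^{-1}$ by a logarithmic factor. For the uniform law, this supremum has order $d^{p+1}$ on a ball and $d^{2p}$ on a cube. These works give nonasymptotic bounds, whereas our results are asymptotic and reach the true threshold $d^p$.

Finally, \citet{Ber17} studied points whose joint law is tilted by a positive power of the Vandermonde determinant. For independent points he conjectured an explicit formula for the solution of the Calabi--Yau equation. In \citet{Ber22} this formula is derived from a zero-free hypothesis on partition functions. We prove it without that hypothesis.

\subsection*{Organisation of the paper}
Section \ref{sec:prelim} fixes the notation. Section \ref{sec:main} states the results and outlines the argument. Section \ref{sec:illustration} gives three examples and Section \ref{sec:conclusion} concludes. All proofs are in the appendix.

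\section{Preliminaries}\label{sec:prelim}

\subsection{General notation}
We write $\lambda$ for Lebesgue measure on $\R^p$ and $\lambda_F$ for its restriction to a set $F$. The symmetric difference of two sets is $A\triangle B$, and $a^+=\max(a,0)$. The notation $a\asymp b$ means that $a/b$ stays between two positive constants. The space $\Pi_d^p$ consists of the polynomials in $p$ variables with complex coefficients and degree at most $d$. Its dimension is $s=s(d)$.

\subsection{Problem setting}
The following assumption is in force in all statements about $\R^p$.

\begin{assumption}\label{as:setting}
The probability measure $\mu$ on $\R^p$ has compact support $S$ and a density $w$. The points $X_1,X_2,\dots$ are independent with law $\mu$, and $\mu_n=\frac1n\sum_{i=1}^n\delta_{X_i}$.
\end{assumption}

All limits are taken along a deterministic sequence of pairs $(n,d)$ with $d\to\infty$. We write $o_P(1)$ for a term which tends to $0$ in probability.

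\subsection{The Christoffel function and its empirical version}
For a finite measure $\nu$ with compact support and for $z\in\C^p$, set
\[
\Lambda_{\nu,d}(z)=\min\Big\{\int|P|^2\,d\nu:\ P\in\Pi_d^p,\ P(z)=1\Big\},\qquad \kappa_{\nu,d}(z)=\frac1{\Lambda_{\nu,d}(z)}.
\]
For real measures and real points, allowing complex coefficients does not change the minimum. If the moment matrix of $\nu$ is invertible, then $\kappa_{\nu,d}$ is the diagonal of the Christoffel--Darboux kernel and $\int\kappa_{\nu,d}\,d\nu=s$.

The moment matrix of $\mu_n$ is almost surely invertible when $n\ge s$, because the zero set of a nonzero polynomial is $\mu$-null. The numbers $\kappa_{\mu_n,d}(X_i)/n$ are then the \emph{leverage scores}. They lie in $[0,1]$ and sum to $s$. Note also that $n\Lambda_{\mu_n,d}$ is nondecreasing in $n$. Given thresholds $\gamma_d>0$, the support estimator is
\[
S_n=\{x\in\R^p:\ \Lambda_{\mu_n,d}(x)\ge\gamma_d\}.
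\]

\subsection{Plurisubharmonic functions}
Let $\Lp$ be the class of plurisubharmonic functions $u$ on $\C^p$ for which $u(z)-\log^+|z|$ is bounded. With $dd^c=\frac i\pi\partial\bar\partial$, the Monge--Amp\`ere measure $\MA(u)=(dd^cu)^p$ of such a function is a probability measure. For $p=1$ it is the Laplacian of $u$ divided by $2\pi$. It is \emph{non-pluripolar}: it gives no mass to the set where a plurisubharmonic function, not identically $-\infty$, equals $-\infty$.

Let $F\subset\R^p$ be compact with $\lambda(F)>0$. Its extremal function $V_F\in\Lp$ is the upper semicontinuous regularization of $\sup\{v\in\Lp:v\le0\text{ on }F\}$. The equilibrium measure $\MA(V_F)$ is carried by $F$. For a ball or a box, $V_F$ is continuous and vanishes on $F$. For a box, $\MA(V_F)$ is the product of the arcsine laws of the sides \citep{BT}. It follows that $\lambda$ and $\mu$ are non-pluripolar.

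\section{Main results}\label{sec:main}

\subsection{Overview}
For a Bernstein--Markov measure $\mu$, the probability measure $s^{-1}\kappa_{\mu,d}\,\mu$ converges to the equilibrium measure of $S$. Its empirical version $s^{-1}\kappa_{\mu_n,d}\,\mu_n$ is at most $(n/s)\mu_n$, because leverage scores are at most $1$. When $n/s\to c$, its limit is therefore at most $c\mu$. We show that this constraint is the only effect of sampling on the exponential scale.

\subsection{Conditions on the support and the density}
The limit theorem uses only Assumption \ref{as:setting}. Some of its consequences use one of the next two assumptions.

\begin{assumption}\label{as:bounded}
The density $w$ is bounded, and $w>0$ almost everywhere on $S$.
\end{assumption}

Write $\varrho(x)=\dist(x,\partial S)$. The following assumption is stronger. It is the setting of \citet{VBP}, with a matching upper bound on the density.

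\begin{assumption}\label{as:smooth}
There are $R>0$ and $r\ge0$ with the following properties.
\begin{enumerate}
\item Each point of $\partial S$ lies in a closed ball of radius $R$ contained in $S$, and in a closed ball of radius $R$ whose interior misses $S$.
\item We have $w\asymp\varrho^r$ on $S$.
\end{enumerate}
\end{assumption}

\subsection{Main result for the empirical Christoffel function}

\begin{proposition}\label{prop:uc}
For each $c>1$ there is exactly one $u_c\in\Lp$ such that
\begin{equation}\label{eq:uc}
u_c\ge0,\qquad \MA(u_c)\le c\mu,\qquad \MA(u_c)=c\mu\ \text{ on }\{u_c>0\}.
\end{equation}
It is the smallest nonnegative $v\in\Lp$ with $\MA(v)\le c\mu$. In particular, $u_c$ is nonincreasing in $c$.
\end{proposition}

\begin{theorem}\label{thm:main}
If $n/s(d)\to c\in(1,\infty)$, then the following limits hold in probability.
\begin{enumerate}
\item $-\frac1{2d}\log\Lambda_{\mu_n,d}\to u_c$ in $L^1_{\rm loc}(\C^p)$, in $L^1_{\rm loc}(\R^p)$ and in $L^1(\mu)$.
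\item $s(d)^{-1}\kappa_{\mu_n,d}\,\mu_n\to\MA(u_c)$ weakly.
\end{enumerate}
\end{theorem}

The theorem also gives the growth of the supremum of the empirical kernel.

\begin{corollary}\label{cor:sup}
Let Assumption \ref{as:bounded} hold, and let $S$ be a union of compact convex sets with nonempty interior. Then, in probability,
\[
\frac1{2d}\log\max_S\kappa_{\mu_n,d}\longrightarrow
\begin{cases}
\max_Su_c>0&\text{if }n/s(d)\to c\in(1,\infty),\\
0&\text{if }n/s(d)\to\infty.
\end{cases}
\]
\end{corollary}

\begin{remark}
Put $m=\max_S\kappa_{\mu_n,d}$. The norm on $C(S)$ of the least squares projection onto $\Pi_d^p$, based on $X_1,\dots,X_n$, lies between $\sqrt{m/n}$ and $\sqrt m$. The corollary thus gives its exact exponential growth rate. When $n/s(d)\to\infty$, however slowly, least squares has the same geometric rate of uniform convergence as best polynomial approximation.
\end{remark}

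\subsection{Main results for support estimation}
Set $S(c)=\{x\in\R^p:u_c(x)=0\}$. This is a subset of $S$, by Lemma \ref{lem:band}. In the next theorem, sublevel sets of $u_c$ are taken in $\R^p$.

\begin{theorem}\label{thm:shape}
Let $n/s(d)\to c\in(1,\infty)$ and $-\frac1{2d}\log\gamma_d\to t\in[0,\infty)$. Then, in probability,
\[
\lambda\big(S_n\setminus\{u_c\le t\}\big)+\lambda\big(\{u_c<t\}\setminus S_n\big)\to0.
\]
If $-\frac1{2d}\log\gamma_d$ decreases to $0$ slowly enough, then $\lambda(S_n\triangle S(c))\to0$ in probability.
\end{theorem}

We call the thresholds \emph{admissible} if $s(d)\gamma_d\to0$ and $\gamma_d^{1/d}\to1$. This covers $\gamma_d\asymp d^{-a}$ for every $a>p$, and in particular the choice of \citet{VBP}.

\begin{theorem}\label{thm:iff}
Let Assumption \ref{as:bounded} hold and let the thresholds be admissible. Then $\lambda(S\triangle S_n)\to0$ in probability if and only if $n/s(d)\to\infty$.
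\end{theorem}

\begin{theorem}\label{thm:smooth}
Let Assumption \ref{as:smooth} hold.
\begin{enumerate}
\item As $c\to\infty$, we have $\lambda(S\setminus S(c))\asymp c^{-2/(2r+1)}$.
\item Let $X$ have law $\mu$ and be independent of the sample. Then the ratio $\Lambda_{\mu_n,d}(X)/\Lambda_{\mu,d}(X)$ tends to $1$ in probability if and only if $n/s(d)\to\infty$.
\end{enumerate}
\end{theorem}

\subsection{Results on projective manifolds and at the critical sample size}\label{sec:manifold}
We prove Theorem \ref{thm:main} in a wider setting, which needs no additional argument. Let $\X$ be a connected compact complex manifold of dimension $p$. Let $L$ be a holomorphic line bundle on $\X$ with a smooth Hermitian metric $|\cdot|$ whose curvature form $\omega$ is positive.

Let $\PSH$ be the set of $\omega$-plurisubharmonic functions. These are locally the sum of a smooth function and a plurisubharmonic function, are not identically $-\infty$, and satisfy $\omega+dd^cv\ge0$. The form $\omega$ is normalized so that $\frac1d\log|P|\in\PSH$ for each nonzero $P\in\mathcal H_d:=H^0(\X,L^d)$. In this setting $s=s(d)=\dim\mathcal H_d$. Let $\PSH_b$ be the set of bounded elements of $\PSH$, and for $v\in\PSH_b$ put
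\[
\MA(v)=\frac{(\omega+dd^cv)^p}{\int_\X\omega^p},\qquad \vol=\MA(0).
\]
We give $\PSH$ the distance $\|\cdot\|_1$ of $L^1(\vol)$. For a positive definite Hermitian form $G$ on $\mathcal H_d$, viewed as a quadratic form, set
\[
K_G(z)=\max_{P\ne0}\frac{|P(z)|^2}{G(P)},\qquad z\in\X.
\]
Polynomials correspond to $\X=\mathbb P^p$ and $L=\mathcal O(1)$.

\begin{theorem}\label{thm:general}
Let $\mu$ be a non-pluripolar probability measure on $\X$, let $\phi\in\PSH$ be continuous, and let $c\in(1,\infty)$. There is exactly one $u\in\PSH_b$ such that
\begin{equation}\label{eq:general}
u\ge\phi,\qquad \MA(u)\le c\mu,\qquad \MA(u)=c\mu\ \text{ on }\{u>\phi\}.
\end{equation}
Let $X_1,X_2,\dots$ be independent with law $\mu$, and put
\[
G_n(P)=\sum_{i=1}^ne^{-2d\phi(X_i)}|P(X_i)|^2.
\]
If $n/s\to c$, then the following limits hold in probability.
\begin{enumerate}
\item $\frac1{2d}\log K_{G_n}\to u$ in $L^1(\sigma)$, for each finite non-pluripolar measure $\sigma$.
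\item $\frac1s\sum_{i=1}^ne^{-2d\phi(X_i)}K_{G_n}(X_i)\,\delta_{X_i}\to\MA(u)$ weakly.
\end{enumerate}
\end{theorem}

Let $P_1,\dots,P_s$ be an orthonormal basis of $\mathcal H_d$ in $L^2(\vol)$. The norm of the Vandermonde determinant is $\Delta(x_1,\dots,x_s)=|\det(P_j(x_i))|$.

\begin{theorem}\label{thm:critical}
Let $\mu=\MA(\psi)$ with $\psi\in\PSH$ continuous, and let $X_1,X_2,\dots$ be independent with law $\mu$.
\begin{enumerate}
\item Let $n/s\to1$ and $\epsilon>0$. With probability tending to $1$, every $P\in\mathcal H_d$ which vanishes at $X_1,\dots,X_n$ and has $\max_\X|P|e^{-d\psi}=1$ satisfies $\|\frac1d\log|P|-\psi\|_1<\epsilon$.
\item With $\En$ the energy defined in \eqref{eq:energy}, we have, in mean,
\[
\frac1{ds}\log\Delta(X_1,\dots,X_s)\longrightarrow\int\psi\,d\mu-\En(\psi).
\]
\item There are constants $b_d$ such that, in $L^1(\vol)$,
\[
\frac1d\int_{\X^{s-1}}\log\Delta(\,\cdot\,,x_2,\dots,x_s)\,d\mu(x_2)\cdots d\mu(x_s)-b_d\longrightarrow\psi.
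\]
\end{enumerate}
\end{theorem}

\begin{remark}
By \citet{Yau}, the hypothesis holds for every smooth positive volume form $\mu$ of mass one. Part 3 is then the formula conjectured by Berman. By part 1 and the Poincar\'e--Lelong formula, the hypersurface through $X_1,\dots,X_{s-1}$, divided by $d$, converges as a current to the K\"ahler form $\omega+dd^c\psi$. The hypothesis also holds for every bounded, compactly supported density on $\R^p$. Such a law has a bounded density with respect to the equilibrium measure of a box, so it has a H\"older continuous potential by \citet{DDG}.
\end{remark}

\subsection{Sketch of the main proofs}
The solution of \eqref{eq:general} is the unique minimizer of
\begin{equation}\label{eq:J}
J(v)=c\int(v-\phi)^+\,d\mu-\En(v),\qquad v\in\PSH_b.
\end{equation}
We bound $\frac1{2ds}\log\det G_n$ from both sides. An inequality of Hadamard type shows that it is asymptotically at most $\min J$.

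The main step is a deterministic lower bound, Lemma \ref{lem:lower}. It involves the leave-one-out kernels, each evaluated at the point which was left out. That point is independent of the kernel, so these values average to an integral against $\mu$. For most sample sizes, leaving out one point changes $\frac1{2d}\log K_{G_n}$ very little in $L^1$. The lower bound is then approximately $J(f)$, for a function $f$ close to $\frac1{2d}\log K_{G_n}$. Hence $f$ nearly minimizes $J$, and it must be close to $u$.

\section{Illustration}\label{sec:illustration}

\subsection{The interval}
For the uniform law on $[-1,1]$, the explicit solution of \citet{Rak} gives $S(c)=[-\sqrt{1-c^{-2}},\sqrt{1-c^{-2}}]$. The lost length is asymptotic to $c^{-2}$, in agreement with Theorem \ref{thm:smooth}. For $n=2s(d)$, a new observation has an exponentially small Christoffel function with limiting probability $1-\sqrt3/2\approx0.13$.

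\subsection{Grids}
Take the regular grid with $d$ points in each direction of a cube. Its empirical measure tends to the uniform law, and $n/s(d)\to p!$. A polynomial of degree $d$ in the first variable vanishes on the grid, so the Christoffel function is zero almost everywhere. For $p\ge2$, independence in Theorem \ref{thm:main} therefore cannot be replaced by equidistribution and separation.

\subsection{The sphere}
Theorem \ref{thm:general} covers some supports of lower dimension. For the unit sphere of $\R^{p+1}$, take for $\X$ the projective quadric which contains it. Then $s(d)$ is the dimension of the space of polynomials restricted to the sphere. The equilibrium measure is the uniform law. If the density of $\mu$ with respect to this law is at least $1/c$, the constraint is inactive and the limit of $-\frac1{2d}\log\Lambda_{\mu_n,d}$ vanishes on the whole sphere.

\section{Conclusion}\label{sec:conclusion}
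At proportional sample size, the empirical Christoffel function solves a constrained Monge--Amp\`ere equation. For bounded densities the constraint is always active, and this locates the threshold for support estimation at $n/d^p\to\infty$.

Some finer questions are not settled here. We give no rate in Theorem \ref{thm:main}. For finite $c$ and polynomial thresholds, we prove that $S_n$ is asymptotically contained in $S(c)$, but not that it fills $S(c)$. The regularity of the free boundary, and the case of pluripolar supports which are not algebraic, also remain to be studied.

\appendix

\section{Tools from pluripotential theory}\label{app:tools}
Appendices \ref{app:tools} to \ref{app:limit} and Appendix \ref{app:critical} use the setting of Section \ref{sec:manifold}. The energy of $v\in\PSH_b$ is
\begin{equation}\label{eq:energy}
\En(v)=\frac1{(p+1)\int_\X\omega^p}\sum_{j=0}^p\int_\X v\,(\omega+dd^cv)^j\wedge\omega^{p-j}.
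\end{equation}
For a continuous function $\psi$, put $H_\psi(P)=\int|P|^2e^{-2d\psi}\,d\vol$. Determinants of Hermitian forms on $\mathcal H_d$ are computed in an $H_0$-orthonormal basis, and we set
\[
D(G)=\frac1{2ds}\log\det G.
\]
We use five known facts. Unless another reference is given, they can be found in \citet{GZ}.

\begin{itemize}
\item[(F1)] The sets $\{v\in\PSH:a\le\max v\le b\}$ are compact. If $v_j\to v$ in $\PSH$, then $\limsup v_j\le v$ everywhere, with equality outside a pluripolar set. For $F$ compact and $g$ continuous, the map $v\mapsto\max_F(v-g)$ is upper semicontinuous on $\PSH$ (Hartogs' lemma).
\item[(F2)] Each $v\in\PSH$ is the limit of a decreasing sequence of smooth elements of $\PSH$.
\item[(F3)] For $u,v\in\PSH_b$, the measure $\MA(u)$ is a non-pluripolar probability measure, and
\[
\MA(\max(u,v))\ge\one_{\{u>v\}}\MA(u)+\one_{\{u\le v\}}\MA(v).
\]
If $\MA(u)=\MA(v)$, then $u-v$ is constant \citep{Blo}.
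\item[(F4)] The energy is nondecreasing and upper semicontinuous, and $\En(v+a)=\En(v)+a$ for constants $a$. Let $u\in\PSH_b$, let $g$ be continuous, and let $u^t$ be the largest element of $\PSH$ below $u+tg$. Then, as $t\to0$,
\[
\En(u^t)=\En(u)+t\int g\,d\MA(u)+o(t)
\]
\citep{BB,BBGZ}.
\item[(F5)] We have $\frac1d\log K_{H_0}\to0$ uniformly \citep{Tian}. For continuous $\psi\in\PSH$, we have $K_{H_\psi}\le e^{2d(\psi+o(1))}$ uniformly, by the submean inequality, and $D(H_\psi)\to-\En(\psi)$ \citep[Theorem A]{BB}.
\end{itemize}

The next two lemmas are standard consequences. The argument for the second one goes back to \citet{Ceg}.

\begin{lemma}\label{lem:dom}
Let $u\in\PSH_b$ and $v\in\PSH$. If $v\le u$ holds $\MA(u)$-almost everywhere, then it holds everywhere.
\end{lemma}
\begin{proof}
Replacing $v$ by $\max(u,v)$, we may assume that $v\in\PSH_b$ and $v\ge u$. By (F3), $\MA(v)\ge\one_{\{v\le u\}}\MA(u)=\MA(u)$. Both measures have mass one, so they are equal and $v-u$ is constant. The constant is $0$, since $\{v\le u\}$ is not empty.
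\end{proof}

\begin{lemma}\label{lem:measure}
Let $\sigma$ be a finite non-pluripolar measure.
\begin{enumerate}
\item If $v_j\to v$ in $\PSH$ and the $v_j$ are uniformly bounded, then $v_j\to v$ in $L^1(\sigma)$.
\item We have $\sup_{v\in\PSH}\sigma(v<\max v-t)\to0$ as $t\to\infty$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $g$ be the weak limit in $L^2(\sigma)$ of a subsequence of $(v_j)$. By Mazur's lemma, suitable convex combinations of the tails of this subsequence converge to $g$, $\sigma$-almost everywhere. They also converge to $v$ in $\PSH$. By (F1), $g=v$ holds $\sigma$-almost everywhere. Hence $\int(v_j-v)\,d\sigma\to0$. Moreover $\int(v_j-v)^+d\sigma\to0$, by (F1) and dominated convergence. This proves part 1.

If part 2 fails, there are $\eta>0$ and $v_j\in\PSH$ with $\max v_j=0$ and $\sigma(v_j<-j)\ge\eta$. We may assume that $v_j\to v\in\PSH$. Part 1, applied to $\max(v_j,-t)$, gives $\sigma(v\le1-t)\ge\eta$ for each $t$. Thus $\sigma(v=-\infty)\ge\eta$, a contradiction.
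\end{proof}

\section{The constrained Monge--Amp\`ere equation}
Let $\mu$, $\phi$ and $c$ be as in Theorem \ref{thm:general}.

\begin{lemma}\label{lem:comparison}
Let $u,v\in\PSH_b$. Suppose that $\MA(u)=c\mu$ on $\{u>\phi\}$, that $\MA(v)\le c\mu$, and that $v\ge\phi$ holds $\mu$-almost everywhere. Then $u\le v$.
\end{lemma}
\begin{proof}
Up to a $\mu$-null set, $\{u>v\}$ is contained in $\{u>\phi\}$. Hence
\[
\one_{\{u>v\}}\MA(v)\le c\one_{\{u>v\}}\mu\le\one_{\{u>v\}}\MA(u).
\]
By (F3), $\MA(\max(u,v))\ge\MA(v)$. The masses agree, so $\max(u,v)=v+a$ for a constant $a\ge0$. If $a>0$, then $u=v+a>\phi$ holds $\mu$-almost everywhere, and so $\MA(u)\ge c\mu$. This is impossible because $c>1$.
\end{proof}

For existence we follow the variational method of \citet{BBGZ}. By Lemma \ref{lem:measure} and (F4), the functional $J$ of \eqref{eq:J} is lower semicontinuous on uniformly bounded subsets of $\PSH$.

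\begin{proposition}\label{prop:min}
The functional $J$ has a unique minimizer in $\PSH_b$. This minimizer is the unique solution of \eqref{eq:general}.
\end{proposition}
\begin{proof}
Since $J(\max(v,\phi))\le J(v)$, there is a minimizing sequence with $v_j\ge\phi$. Put $m_j=\max v_j$ and fix $c'\in(1,c)$. By Lemma \ref{lem:measure}, there is $t$ such that $c\,\mu(v_j\ge m_j-t)\ge c'$ for all $j$. As $\En(v_j)\le m_j$, we get
\[
J(v_j)\ge c'(m_j-t-\max\phi)-m_j.
\]
Hence $(m_j)$ is bounded. Compactness and lower semicontinuity give a minimizer.

Let $u$ be any minimizer, let $g$ be continuous and let $t>0$. Since $u^t\le u+tg$, (F4) gives
\[
0\le J(u^t)-J(u)\le c\int\big[(u+tg-\phi)^+-(u-\phi)^+\big]d\mu-t\int g\,d\MA(u)+o(t).
\]
Divide by $t$ and let $t\to0$. We obtain
\[
\int g\,d\MA(u)\le c\int_{\{u>\phi\}}g\,d\mu+c\int_{\{u=\phi\}}g^+\,d\mu.
\]
Taking first $g\le0$ and then $g\ge0$ yields $c\one_{\{u>\phi\}}\mu\le\MA(u)\le c\one_{\{u\ge\phi\}}\mu$. By Lemma \ref{lem:dom}, $u\ge\phi$ everywhere. So every minimizer solves \eqref{eq:general}. By Lemma \ref{lem:comparison}, this problem has at most one solution.
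\end{proof}

\section{Bounds on the determinant}
Both bounds in this appendix are deterministic. We write $|\cdot(x)|^2$ for the form $P\mapsto|P(x)|^2$. For a positive definite form $F$ and $a\ge0$, the rank one update formula reads
\begin{equation}\label{eq:rankone}
\det\big(F+a|\cdot(x)|^2\big)=\big(1+aK_F(x)\big)\det F.
\end{equation}
Also, $F\le F'$ implies $\det F\le\det F'$ and $K_F\ge K_{F'}$.

\subsection{Upper bound}
\begin{lemma}\label{lem:upper}
Let $\chi$ be continuous, let $\psi\in\PSH$ be continuous, and let $n=O(s)$. Uniformly over $x_1,\dots,x_n\in\X$ and over forms $0\le H\le H_\psi$, we have
\[
D\Big(H+\sum_{i=1}^ne^{-2d\chi(x_i)}|\cdot(x_i)|^2\Big)\le\frac1s\sum_{i=1}^n(\psi-\chi)^+(x_i)-\En(\psi)+o(1).
\]
\end{lemma}
\begin{proof}
Replace $H$ by $H_\psi$ and add the points one at a time. By \eqref{eq:rankone}, the determinant is at most $\det H_\psi\prod_i\big(1+e^{-2d\chi(x_i)}K_{H_\psi}(x_i)\big)$. Now use (F5) and $\log(1+e^y)\le y^++\log2$.
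\end{proof}

\subsection{Lower bound}
The proof of the next lemma lowers the weights of the points of high leverage. Such a reweighting was used for a different purpose by \citet{CLM}.

\begin{lemma}\label{lem:lower}
Let $H$ be positive definite, let $x_1,\dots,x_n\in\X$ and let $a_1,\dots,a_n>0$. Put
\[
G=H+\sum_{i=1}^na_i|\cdot(x_i)|^2,\qquad G^i=G-a_i|\cdot(x_i)|^2,\qquad k_i=a_iK_{G^i}(x_i).
\]
Let $\psi$ be continuous and let $I\subset\{1,\dots,n\}$. Suppose that $K_G\le e^{2d\psi}$ on $\X$, and that $K_{G^i}\le e^{2d\psi}$ on $\X$ for each $i\in I$. Then
\[
\det G\ge(4n+4)^{-s}\,\det H_\psi\,\prod_{i\in I}\frac{1+k_i}2.
\]
\end{lemma}
\begin{proof}
Removing from $I$ an index with $k_i\le1$ does not decrease the right side. We may therefore assume that $k_i>1$ for all $i\in I$. Choose linear forms $e_i$ on $\mathcal H_d$ with $|e_i(P)|^2=a_i|P(x_i)|^2$, and set
\[
G'=H+\sum_{i\notin I}|e_i|^2+\sum_{i\in I}k_i^{-1}|e_i|^2.
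\]

We first compare $G'$ with $G$. Raise the coefficients $k_i^{-1}$ to $1$, one at a time. When the index $i$ is treated, the sum $F$ of all the other terms satisfies $H\le F\le G^i$. Hence $k:=a_iK_F(x_i)\ge k_i$. By \eqref{eq:rankone}, this step multiplies the determinant by $(1+k)/(1+k/k_i)$. This ratio increases with $k$, so it is at least $(1+k_i)/2$. Thus
\begin{equation}\label{eq:GG}
\det G\ge\det G'\prod_{i\in I}\frac{1+k_i}2.
\end{equation}

We next compare $G'$ with $H_\psi$. For $i\in I$, the definition of $k_i$ gives $\ell_i\in\mathcal H_d$ with $e_i(\ell_i)=1$ and $G^i(\ell_i)=1/k_i$. The hypothesis on $K_{G^i}$ yields
\begin{equation}\label{eq:ell}
|\ell_i|\le k_i^{-1/2}e^{d\psi}\quad\text{on }\X.
\end{equation}
Define $AP=(P,e_1(P),\dots,e_n(P))$ in the Hilbert space $(\mathcal H_d,H)\oplus\C^n$, so that $\|AP\|^2=G(P)$. Let $\xi_i$ be the $i$th coordinate vector of $\C^n$. Then $A\ell_i=\xi_i+y_i$, where $\|y_i\|^2=G^i(\ell_i)=1/k_i$.

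Given $P\in\mathcal H_d$, put $Q=P-\sum_{i\in I}e_i(P)\ell_i$. We have
\[
AQ=\Big(AP-\sum_{i\in I}e_i(P)\xi_i\Big)-\sum_{i\in I}e_i(P)y_i.
\]
The triangle and Cauchy--Schwarz inequalities give
\[
G(Q)^{1/2}\le\Big(H(P)+\sum_{i\notin I}|e_i(P)|^2\Big)^{1/2}+\sum_{i\in I}\frac{|e_i(P)|}{k_i^{1/2}}\le\big((n+1)G'(P)\big)^{1/2}.
\]
Combining this with $K_G\le e^{2d\psi}$ and \eqref{eq:ell}, we find that
\[
|P|e^{-d\psi}\le G(Q)^{1/2}+\sum_{i\in I}\frac{|e_i(P)|}{k_i^{1/2}}\le2\big((n+1)G'(P)\big)^{1/2}\quad\text{on }\X.
\]
Squaring and integrating gives $H_\psi\le(4n+4)G'$. Take determinants and use \eqref{eq:GG}.
\end{proof}

\section{Proof of the limit theorems}\label{app:limit}

\subsection{Proof of Theorem \ref{thm:general}}
Existence and uniqueness of $u$ were shown in Proposition \ref{prop:min}. The rest is a leave-one-out argument, in the spirit of the cavity method of statistical physics.

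\medskip\noindent\emph{Step 1: regularization.}
Put $T=\max u+2$ and $H=e^{-2dT}H_0$. For $m\ge0$, set
\[
\widetilde G_m=H+G_m,\qquad v_m=\frac1{2d}\log K_{\widetilde G_m},\qquad D_m=D(\widetilde G_m).
\]
The function $K_{\widetilde G_m}$ is a sum of squared norms of sections, so $v_m\in\PSH$. As $m$ increases, $v_m$ decreases and $D_m$ increases. We have
\[
e^{-2dT}H_0\le\widetilde G_m\le\big(e^{-2dT}+me^{-2d\min\phi}\max K_{H_0}\big)H_0.
\]
By (F5), for large $d$, all the $v_m$ with $m\le2cs$ therefore belong to the compact set
\[
\mathcal K=\{v\in\PSH:\ \min\phi-1\le v\le T+1\}.
\]

\medskip\noindent\emph{Step 2: upper bound.}
By (F2), there are continuous $\psi_j\in\PSH$ which decrease to $u$. For large $j$ we have $\psi_j\le T$, and hence $H\le H_{\psi_j}$. Lemma \ref{lem:upper} and the monotonicity of $\En$ give
\[
D_n\le\frac1s\sum_{i=1}^n(\psi_j-\phi)^+(X_i)-\En(u)+o(1).
\]
The right side converges in mean to $c\int(\psi_j-\phi)^+d\mu-\En(u)$. Letting $j\to\infty$, we obtain
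\begin{equation}\label{eq:up}
\E\big(D_n-J(u)\big)^+\to0.
\end{equation}

\medskip\noindent\emph{Step 3: lower bound.}
In this step and the next, we assume that
\begin{equation}\label{eq:stable}
\E\|v_{n-1}-v_n\|_1\to0.
\end{equation}
Fix $\epsilon>0$. For each $f\in\mathcal K$, (F2) and (F4) provide a continuous $\psi_f\in\PSH$ with $\psi_f\ge f+\epsilon/2$ and $\En(\psi_f)\le\En(f)+\epsilon$. By Hartogs' lemma and Lemma \ref{lem:measure}, there is $\theta_f\in(0,\epsilon)$ such that
\begin{equation}\label{eq:nbhd}
v\in\mathcal K,\ \|v-f\|_1<2\theta_f\quad\Longrightarrow\quad v\le\psi_f\ \text{ and }\ \int|v-f|\,d\mu\le\epsilon.
\end{equation}
Cover $\mathcal K$ by finitely many of the open balls with center $f$ and radius $\theta_f$. Let $\theta$ be the smallest of their radii. This cover does not depend on $n$ or $d$. From now on, $f$ denotes the random center of the first ball which contains $v_n$.

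Let $v^i\in\mathcal K$ be defined like $v_n$, but with the point $X_i$ left out. Put
\[
I=\{i\le n:\ \|v^i-v_n\|_1<\theta\},\qquad Y_i=(v^i-\phi)^+(X_i).
\]
By \eqref{eq:nbhd}, we have $v_n\le\psi_f$, and $v^i\le\psi_f$ for $i\in I$. So Lemma \ref{lem:lower} applies with $\psi=\psi_f$ and $a_i=e^{-2d\phi(X_i)}$. In that lemma, $\log(1+k_i)\ge2dY_i$. We use (F5) for the finitely many possible functions $\psi_f$, and find that
\begin{equation}\label{eq:low0}
D_n\ge\frac1s\sum_{i\in I}Y_i-\En(f)-\epsilon-o(1),
\end{equation}
where the term $o(1)$ is deterministic.

The $Y_i$ are uniformly bounded. By exchangeability, Markov's inequality and \eqref{eq:stable}, we have $\E(n-|I|)=o(n)$. Since $X_i$ is independent of $v^i$, and since $v^i\ge v_n$,
\[
\E Y_i=\E\int(v^i-\phi)^+d\mu\ge\E\int(v_n-\phi)^+d\mu\ge\E\int(f-\phi)^+d\mu-\epsilon.
\]
Taking expectations in \eqref{eq:low0} now gives
\begin{equation}\label{eq:low}
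\E D_n\ge\E J(f)-(c+1)\epsilon-o(1).
\end{equation}

\medskip\noindent\emph{Step 4: identification of the limit.}
We have $J(f)\ge J(u)$, and $\epsilon$ is arbitrary. Hence \eqref{eq:up} and \eqref{eq:low} imply that $D_n\to J(u)$ in mean. They also imply that
\[
\limsup\E\big[J(f)-J(u)\big]\le(c+1)\epsilon.
\]
Fix $\eta>0$. The functional $J$ is lower semicontinuous on the compact set $\mathcal K$, and $u$ is its only minimizer. So there is $\beta>0$, independent of $\epsilon$, such that $J(v)\ge J(u)+\beta$ whenever $v\in\mathcal K$ and $\|v-u\|_1\ge\eta$. Since $\|v_n-f\|_1<\epsilon$, Markov's inequality gives, for $\epsilon<\eta$,
\[
\limsup\Pr\big(\|v_n-u\|_1\ge2\eta\big)\le(c+1)\epsilon/\beta.
\]
Letting $\epsilon\to0$ shows that $v_n\to u$ in probability.

\medskip\noindent\emph{Step 5: removal of \eqref{eq:stable}.}
Since the $v_m$ decrease and stay in $\mathcal K$,
\[
\sum_{1\le m\le2cs}\E\|v_{m-1}-v_m\|_1\le T+2-\min\phi.
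\]
Hence there are deterministic integers $n^-\in[n-\sqrt s,n]$ and $n^+\in[n,n+\sqrt s]$ at which the summand is $O(s^{-1/2})$. Both sequences satisfy \eqref{eq:stable}, and $n^\pm/s\to c$. We have $v_{n^+}\le v_n\le v_{n^-}$ and $D_{n^-}\le D_n\le D_{n^+}$. Thus $v_n\to u$ and $D_n\to J(u)$ in probability, for every sequence with $n/s\to c$.

\medskip\noindent\emph{Step 6: removal of the regularization.}
By Hartogs' lemma, $v_n\le T-1$ with probability tending to $1$. On this event $H_0\le e^{2d(T-1)}\widetilde G_n$, that is, $H\le e^{-2d}\widetilde G_n$. Hence
\[
(1-e^{-2d})\widetilde G_n\le G_n\le\widetilde G_n.
\]
So $\frac1{2d}\log K_{G_n}-v_n$ tends uniformly to $0$, in probability. Part 1 now follows from Lemma \ref{lem:measure}. We also obtain $D(G_n)\to J(u)$ in probability.

\medskip\noindent\emph{Step 7: the leverage scores.}
We differentiate the determinant with respect to the weight, as in \citet{BBW}. Let $\tau_n$ be the measure in part 2. Fix a continuous $g$, and let $\Phi(t)$ be the value of $D(G_n)$ when $\phi$ is replaced by $\phi+tg$. The function $\Phi$ is convex, by the Cauchy--Binet formula, and $\Phi'(0)=-\int g\,d\tau_n$.

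Fix $t$. Apply Lemma \ref{lem:upper} with $H=0$, with $\chi=\phi+tg$, and with continuous elements of $\PSH$ decreasing to $u^t$. Since $u^t-tg\le u$, this gives
\[
\Phi(t)\le c\int(u-\phi)^+d\mu-\En(u^t)+o_P(1).
\]
On the other hand, $\Phi(t)\ge\Phi(0)+t\Phi'(0)$ and $\Phi(0)=J(u)+o_P(1)$. Therefore
\[
t\int g\,d\tau_n\ge\En(u^t)-\En(u)-o_P(1).
\]
Use this for small $t$ of both signs, together with (F4). It follows that $\int g\,d\tau_n\to\int g\,d\MA(u)$ in probability. \qed

\subsection{Proof of Proposition \ref{prop:uc} and Theorem \ref{thm:main}}
Take $\X=\mathbb P^p$ and $L=\mathcal O(1)$ with the Fubini--Study metric, and put $h(z)=\frac12\log(1+|z|^2)$. Then $\mathcal H_d=\Pi_d^p$, and the pointwise norm of a polynomial is its modulus times $e^{-dh}$. The map $v\mapsto v+h$ identifies $\PSH_b$ with $\Lp$ and preserves Monge--Amp\`ere measures.

Choose $R_0$ with $S\subset\{|z|\le R_0\}$. The function $\phi=\log^+(|z|/R_0)-h$ extends to a continuous element of $\PSH$, and $\phi+h=0$ on $S$. Let $u$ solve \eqref{eq:general}, and set $u_c=u+h$. Then $u_c\ge\log^+(|z|/R_0)\ge0$. As $\mu$ and $\MA(u)$ are carried by $S$, the function $u_c$ solves \eqref{eq:uc}. Uniqueness and minimality follow from Lemma \ref{lem:comparison}.

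With these choices, $G_n$ is $n$ times the squared norm of $L^2(\mu_n)$, so that $K_{G_n}=n^{-1}e^{-2dh}\kappa_{\mu_n,d}$. Since $\log n=o(d)$, Theorem \ref{thm:main} follows from Theorem \ref{thm:general}. \qed

\section{Proofs of the results on support estimation}

\subsection{Two lemmas}
For $x\in\R^p\setminus S$, put $a=\dist(x,S)$, $b=a+\diam S$ and $P_x(y)=1-b^{-2}\sum_j(y_j-x_j)^2$. Then
\begin{equation}\label{eq:peak}
P_x(x)=1,\qquad 0\le P_x\le1-a^2/b^2\ \text{ on }S.
\end{equation}

\begin{lemma}\label{lem:band}
Let $c>1$.
\begin{enumerate}
\item We have $S(c)\subset S$ and $\mu(u_c>0)\le1/c$.
\item If $v\in\Lp$ vanishes on $S$, then $\MA(v)\le\MA(u_c)\le c\mu$ on $S(c)$.
\item If $w$ is bounded, then $\lambda(S\setminus S(c))>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x\in\R^p\setminus S$. The function $\frac12\log\big(|P_x|/(1-a^2/b^2)\big)$ is at most $u_c$ on $S$, hence everywhere by Lemma \ref{lem:dom}. So $u_c(x)>0$. Moreover, $c\mu(u_c>0)$ is at most the mass of $\MA(u_c)$, which is $1$. This proves part 1.

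In part 2, Lemma \ref{lem:dom} gives $v\le u_c$. By (F3), $\MA(u_c)\ge\one_{\{u_c\le v\}}\MA(v)$, and the set $\{u_c\le v\}$ contains $S(c)$.

For part 3, let $\Omega$ be the smallest coordinate box containing $S$, and pick $y\in S\cap\partial\Omega$. If $B$ is a small ball around $y$, the product arcsine density of $\Omega$ exceeds $c\|w\|_\infty$ on $B\cap\Omega$. Part 2 with $v=V_\Omega$ gives $\lambda(B\cap S(c))=0$. But $\lambda(B\cap S)>0$, because $\mu(B)>0$.
\end{proof}

The next identity is well known in regression theory, see for instance \citet{Mou}.

\begin{lemma}\label{lem:loo}
For $n\ge s$ we have $\E\int(1+n\Lambda_{\mu_n,d})^{-1}\,d\mu=s/(n+1)$.
\end{lemma}
\begin{proof}
By the Sherman--Morrison formula, $(1+n\Lambda_{\mu_n,d}(X_{n+1}))^{-1}$ is the leverage score of $X_{n+1}$ in the sample of size $n+1$. These $n+1$ scores are exchangeable and sum to $s$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:shape}}
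Put $U=-\frac1{2d}\log\Lambda_{\mu_n,d}$ and $t_d=-\frac1{2d}\log\gamma_d$, so that $S_n=\{U\le t_d\}$. Testing with $d$th powers of linear forms gives $U(x)\ge\log(|x|/R_0)$. The same bound holds for $u_c$. All the sets involved therefore lie in a fixed ball $B\subset\R^p$.

By Theorem \ref{thm:main}, $\|U-u_c\|_{L^1(\lambda_B)}\to0$ in probability. So for each $\eta>0$, the set $B\cap\{|U-u_c|>\eta\}$ has measure $o_P(1)$. The measure of $B\cap\{0<|u_c-t|\le2\eta\}$ tends to $0$ with $\eta$. For large $d$, these two sets cover both sets in the first claim, which follows.

If $t_d\downarrow0$ slowly enough, then $\|U-u_c\|_{L^1(\lambda_B)}/t_d\to0$ in probability. This ratio bounds $\lambda(S(c)\setminus S_n)$, which gives the second claim. \qed

\subsection{Proof of Theorem \ref{thm:iff}}
Suppose that $n/s\to\infty$. By Lemma \ref{lem:loo} and Markov's inequality,
\[
\E\,\mu(S\setminus S_n)\le(1+n\gamma_d)\frac s{n+1}\le\frac sn+s\gamma_d\to0.
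\]
As $\lambda_S\ll\mu$, we get $\lambda(S\setminus S_n)\to0$ in probability. Next, fix $\eta>0$ and test with $P_x^{\lfloor d/2\rfloor}$. By \eqref{eq:peak}, $\Lambda_{\mu_n,d}(x)$ is exponentially small in $d$, uniformly over $\dist(x,S)\ge\eta$. Since $\gamma_d^{1/d}\to1$, the set $S_n$ eventually lies in the $\eta$-neighborhood of $S$. As $S$ is compact, $\lambda(S_n\setminus S)\to0$.

Conversely, suppose that $n\le cs$ along a subsequence, for some $c\in(1,\infty)$. Put $m=\lceil cs\rceil$. Then
\begin{equation}\label{eq:mono}
\Lambda_{\mu_n,d}\le n\Lambda_{\mu_n,d}\le m\Lambda_{\mu_m,d},
\end{equation}
so $S_n\subset\{\Lambda_{\mu_m,d}\ge\gamma_d/m\}$. Theorem \ref{thm:shape} applies to this larger set with $t=0$. Along the subsequence, it gives $\lambda(S\setminus S_n)\ge\lambda(S\setminus S(c))-o_P(1)$. The first term on the right is positive by Lemma \ref{lem:band}. \qed

\subsection{Proof of Corollary \ref{cor:sup}}
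We first note that if $v\in\Lp$ satisfies $v\le a$ almost everywhere on $S$, then $v\le a$ on all of $S$. Indeed, let $x\in S$ and use polar coordinates in a convex body which contains $x$ and lies in $S$. They provide a segment ending at $x$ on which $v\le a$ almost everywhere. By Wiener's criterion, a subset of full measure of a segment is not thin at the endpoint, in the complex line which contains it. Thus $v(x)\le a$.

Let $n/s\to c\in(1,\infty)$. Hartogs' lemma bounds $\frac1{2d}\log\max_S\kappa_{\mu_n,d}$ above by $\max_Su_c+o_P(1)$. Convergence in $L^1(\lambda_S)$ bounds it below by the essential supremum of $u_c$ on $S$, minus $o_P(1)$. The two bounds agree by the first paragraph. They are positive by Lemma \ref{lem:band}.

As $c\to\infty$, the functions $u_c$ decrease to some $u_\infty\in\Lp$, since they all exceed $\log^+(|z|/R_0)$. By Lemma \ref{lem:band}, $u_\infty=0$ almost everywhere on $S$, hence everywhere on $S$. Upper semicontinuity and compactness give $\max_Su_c\to0$.

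Now let $n/s\to\infty$ and fix $\epsilon>0$. Choose $c$ with $\max_Su_c<\epsilon$, and extract from the sample $\lfloor n/m\rfloor$ disjoint blocks of size $m=\lceil cs\rceil$. Call a block good if its own empirical kernel is at most $e^{2d\epsilon}$ on $S$. By the first case and Markov's inequality, at least half of the blocks are good with probability tending to $1$. On this event, summing over the good blocks gives $1\le\kappa_{\mu_n,d}\le4e^{2d\epsilon}$ on $S$. \qed

\subsection{Proof of Theorem \ref{thm:smooth}}
Below, $C$ denotes constants which depend only on $\mu$. The boundary of $S$ is a compact $C^{1,1}$ hypersurface \citep{Wal}. Hence
\begin{equation}\label{eq:layer}
\lambda_S(\varrho<t)\asymp t,\qquad \int_{\{\varrho<t\}}\varrho^{-1/2}\,d\lambda_S\le Ct^{1/2}\qquad(0<t\le R).
\end{equation}
Let $x\in S$ with $\varrho(x)<R$. The two balls of Assumption \ref{as:smooth} at a nearest boundary point are tangent, and $x$ lies on the line through their centers. In particular, $x$ is at distance $\varrho(x)$ from the boundary of the inner ball.

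For the weight $(1-|x|^2)^a$ on the unit ball, with $a\ge0$, the Christoffel function is comparable to $d^{-p}\big(\sqrt{1-|x|^2}+1/d\big)^{2a+1}$ on that ball (\citealp{PX}; this is classical for $p=1$). We compare with such weights on a ball of radius $R$ inside $S$, as in \citet{VBP}, and with Lebesgue measure on a ball containing $S$. This gives, on $S$,
\begin{equation}\label{eq:pop}
\frac sC\le\kappa_{\mu,d}\le\frac{Cs}{(\varrho+d^{-2})^{r+1/2}},\qquad \kappa_{\lambda_S,d}\le\frac{Cs}{(\varrho+d^{-2})^{1/2}}.
\end{equation}

\medskip\noindent\emph{Upper bound in part 1.}
Put $\nu=\MA(V_S)$. By \eqref{eq:pop}, $\max_S\kappa_{\lambda_S,d}=e^{o(d)}$, which is the Bernstein--Markov property. By \citet[Theorem B]{BBW}, this implies that $s^{-1}\kappa_{\lambda_S,d}\,\lambda_S\to\nu$ weakly. Thus $\nu\le C\varrho^{-1/2}\lambda_S$.

Since $S$ is a union of balls, $V_S$ vanishes on $S$. Let $A=S\setminus S(c)$. Both $\nu$ and $\MA(u_c)$ are probability measures on $S$, and $\nu\le\MA(u_c)$ on $S(c)$ by Lemma \ref{lem:band}. Hence $c\mu(A)=\MA(u_c)(A)\le\nu(A)$. For some constant $C_1$, we therefore have
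\[
\int_A\big(c\varrho^r-C_1\varrho^{-1/2}\big)\,d\lambda\le0.
\]
Let $t=(2C_1/c)^{2/(2r+1)}$. Where $\varrho\ge t$, the integrand is at least $C_1t^{-1/2}$. By \eqref{eq:layer}, $\lambda(A\cap\{\varrho\ge t\})\le Ct$, and so $\lambda(A)\le Ct$.

\medskip\noindent\emph{Lower bound in part 1.}
Let $x^0\in S$ with $0<\varrho(x^0)<R$. Choose orthonormal coordinates in which the corresponding outer ball is centered at $0$ and $x^0=(0,\dots,0,R+\varrho(x^0))$. Put $b=R+\diam S$ and
\[
F(z)=(z_1^2,\dots,z_{p-1}^2,z_1^2+\dots+z_p^2),\qquad \Omega=[0,b^2]^{p-1}\times[R^2,b^2].
\]
Then $F(S)\subset\Omega$ and $|F(z)|\asymp|z|^2$. So $v=\frac12V_\Omega\circ F$ belongs to $\Lp$ and vanishes on $S$. Off the coordinate hyperplanes, $F$ is a local biholomorphism with Jacobian $2^pz_1\cdots z_p$. Pulling back the arcsine laws shows that, near $x^0$, the measure $\MA(v)$ has the density
\[
\frac{|x_p|}{\pi^p\sqrt{(|x|^2-R^2)(b^2-|x|^2)}}\prod_{j<p}\frac1{\sqrt{b^2-x_j^2}}\ \ge\ \frac{\varrho(x)^{-1/2}}C
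\]
with respect to $\lambda$. The constant does not depend on $x^0$. By Lemma \ref{lem:band} and a countable covering, $\varrho^{-1/2}\le Cc\varrho^r$ almost everywhere on $S(c)\cap\{0<\varrho<R\}$. So $S(c)$ misses almost all of the layer $\{\varrho<(Cc)^{-2/(2r+1)}\}$. Now use \eqref{eq:layer}.

\medskip\noindent\emph{Part 2.}
Write $\Lambda=\Lambda_{\mu,d}$, $\kappa=1/\Lambda$ and $q=(\Lambda_{\mu_n,d}+1/n)/(\Lambda+1/n)$, and let $n\ge s$. Testing with the population minimizer gives $\E\Lambda_{\mu_n,d}\le\Lambda$. So $\E q\le1$ at each point. By Lemma \ref{lem:loo} and the identity $\int\kappa\,d\mu=s$,
\[
\int\frac{\E[q+q^{-1}-2]}{\Lambda+1/n}\,d\mu\le\int\frac{\E[q^{-1}]-1}{\Lambda+1/n}\,d\mu\le s-\int\frac{d\mu}{\Lambda+1/n}=\int\frac{\kappa^2}{n+\kappa}\,d\mu.
\]
Together with \eqref{eq:pop}, this gives
\[
\E\big[q(X)+q(X)^{-1}-2\big]\le C\int_S\varrho^{-1/2}\min\Big(1,\frac sn\varrho^{-r-1/2}\Big)\,d\lambda.
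\]
If $n/s\to\infty$, the right side tends to $0$ by dominated convergence, so $q(X)\to1$ in probability. Also $\kappa(X)/n\to0$ almost surely. The claim follows from $\Lambda_{\mu_n,d}/\Lambda=q+(q-1)\kappa/n$.

If instead $n\le cs$ along a subsequence, with $c>1$, use Lemma \ref{lem:band} to choose $\eta>0$ with $\mu(u_c>\eta)>0$. By \eqref{eq:mono} and Theorem \ref{thm:main}, $\Lambda_{\mu_n,d}(X)\le e^{-\eta d}$ with probability bounded away from $0$ along this subsequence. By \eqref{eq:pop}, $\Lambda(X)\ge d^{-p-2r-1}/C$. So the ratio does not tend to $1$. \qed

\section{Proof of Theorem \ref{thm:critical}}\label{app:critical}
Let $\mathcal K_\psi=\{v\in\PSH:\max_\X(v-\psi)=0\}$. This set is compact by (F1).

\medskip\noindent\emph{Part 1.}
For a closed ball $B\subset\X$ of positive radius and for $\eta>0$, put
\[
\mathcal F_{B,\eta}=\{v\in\mathcal K_\psi:\ \max_B(v-\psi)\ge-\eta\}.
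\]
These sets are closed, by Hartogs' lemma. Their intersection is $\{\psi\}$, because elements of $\PSH$ are upper semicontinuous. By compactness, the intersection of finitely many of them already lies in $\{\|v-\psi\|_1<\epsilon\}$. It is therefore enough to fix $B$ and $\eta$, and to show that with probability tending to $1$, all the sections $P$ in the statement satisfy $\frac1d\log|P|\in\mathcal F_{B,\eta}$.

Let $\sigma$ be the normalized restriction of $\vol$ to $B$. Put $\mu'=(\mu+\sigma)/2$ and $m=2\lfloor n-n^{2/3}\rfloor$, so that $m/s\to2$. Build a sample of size $m$ from $\mu'$ by tossing $m$ independent fair coins. On heads, take the next unused point of $X_1,X_2,\dots$. On tails, take an independent point of law $\sigma$. With probability tending to $1$, there are at most $n$ heads.

Apply Theorem \ref{thm:general} to this sample, with $\phi=\psi$ and $c=2$, and call its form $G$. As $\MA(\psi)=\mu\le2\mu'$, the solution of \eqref{eq:general} is $\psi$ itself. By Hartogs' lemma, $K_G\le e^{2d\psi+d\eta}$ on $\X$ with probability tending to $1$. On both events, every $P$ as in the statement satisfies
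\[
1=\max_\X|P|^2e^{-2d\psi}\le e^{d\eta}G(P)\le me^{d\eta}\max_B|P|^2e^{-2d\psi}.
\]
Since $m\le e^{d\eta}$ for large $d$, we get $\frac1d\log|P|\in\mathcal F_{B,\eta}$.

\medskip\noindent\emph{Part 2.}
We first check that $v\mapsto\int v\,d\mu$ is finite and continuous on $\PSH$. For smooth $\psi'\in\PSH$, integration by parts gives
\[
\Big|\int v\,d\MA(\psi)-\int v\,d\MA(\psi')\Big|\le2p\|\psi-\psi'\|_\infty,
\]
first for bounded $v$, and then for all $v\in\PSH$ by monotone convergence. The second integral is continuous in $v$. By (F2) and Dini's theorem, the right side can be made arbitrarily small. This proves the claim.

Since $\mu$ does not charge hypersurfaces, almost surely the sections which vanish at all the $X_j$ with $j\le s$ and $j\ne i$ form a line. Let $Q_i$ span this line, normalized so that $f_i=\frac1d\log|Q_i|$ lies in $\mathcal K_\psi$. The function $f_i$ is independent of $X_i$. By part 1, the continuity just shown and the compactness of $\mathcal K_\psi$,
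\begin{equation}\label{eq:defect}
\E\big[(\psi-f_i)(X_i)\big]=\E\int(\psi-f_1)\,d\mu\to0.
\end{equation}

Lagrange interpolation gives $|P|e^{-d\psi}\le\sum_i|P(X_i)|e^{-df_i(X_i)}$ on $\X$, for each $P\in\mathcal H_d$. The Cauchy--Schwarz inequality then yields the first of the following bounds, and (F5) yields the second:
\[
H_\psi\le s\sum_{i=1}^se^{-2df_i(X_i)}|\cdot(X_i)|^2,\qquad \sum_{i=1}^se^{-2d\psi(X_i)}|\cdot(X_i)|^2\le se^{o(d)}H_\psi.
\]
The determinant of $\sum_{i\le s}a_i|\cdot(X_i)|^2$ is $\Delta(X_1,\dots,X_s)^2\prod_ia_i$. Taking determinants and using (F5), we obtain
\[
\frac1s\sum_{i=1}^sf_i(X_i)-o(1)\le\frac1{ds}\log\Delta(X_1,\dots,X_s)+\En(\psi)\le\frac1s\sum_{i=1}^s\psi(X_i)+o(1).
\]
Since $f_i\le\psi$, both averages converge in mean to $\int\psi\,d\mu$, by \eqref{eq:defect} and the law of large numbers.

\medskip\noindent\emph{Part 3.}
We have $\frac1d\log\Delta(\,\cdot\,,X_2,\dots,X_s)=f_1+Z$ for a real random variable $Z$. Evaluating at $X_1$ and using the bounds of part 2 shows that $Z$ is integrable. Put $b_d=\E Z$. The function in the statement is then $\E f_1$. By part 1 and the compactness of $\mathcal K_\psi$, we have $\|\E f_1-\psi\|_1\le\E\|f_1-\psi\|_1\to0$. \qed

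\end{document}
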